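# Unramified Galois groups of specializations of a Galois cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y\to\mathbb P^m$ be a Galois cover with group $\Gamma$. Its fibres over points of $\mathbb P^m(\mathbb F_q(t))$ give a family of $\Gamma$-extensions, usually a very thin one. We find the moments of the Galois groups of their maximal unramified extensions, for fixed $q$ of large characteristic and height tending to infinity, when $Y$ has no unramified covers of its own at the relevant primes. The moments are those of the non-abelian Cohen–Lenstra–Martinet heuristics. In particular, this holds for splitting fields of random polynomials of any degree.

## 1. Introduction

### 1.1. Overview

Most Galois extensions that one can write down come from specialization: one takes a Galois cover $Y\to\mathbb P^m$ and its fibre $K_a$ over a rational point $a$. The basic example is $(\mathbb P^1)^n\to\mathbb P^n$, whose fibres give the splitting fields of polynomials of degree $n$. We ask how the class group of $K_a$, and more generally the Galois group of its maximal unramified extension, is distributed when $a$ is ordered by height.

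For the family of *all* $\Gamma$-extensions there are precise predictions, due to Cohen–Lenstra [CL] and Cohen–Martinet [CM] for class groups and to Liu–Wood–Zureick-Brown [LWZB] in general. Over $\mathbb F_q(t)$ each predicted moment is known for large $q$ [LL1]. The proofs move the branch points independently of one another.

In a family of specializations this is impossible. If the branch locus has degree $k$, a point of height $q^d$ has about $(m+1)d$ parameters and produces $kd$ branch points. For polynomials of degree $n$ we have $m+1=n+1$ and $k=2n-2$. In this paper we show that the predicted moments hold nonetheless.

### 1.2. Main results

Fix a finite Galois cover $Y\to\mathbb P^m$ over a number field, with group $\Gamma\neq1$ and with $Y$ normal and geometrically irreducible. Its branch locus is given by a squarefree form $\Delta$ of degree $k$. Fix a model over a ring of $S$-integers. All finite fields $\mathbb F_q$ are algebras over this ring, and $p$ denotes their characteristic.

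Let $\mathcal E_d$ be the set of $a\in\mathbb F_q[t]^{m+1}$ of degree $d$ such that $\Delta(a)$ is squarefree of degree $kd$ and $a(\infty)$ splits completely in $Y$. For large $p$ and $d$, each $a\in\mathcal E_d$ gives a $\Gamma$-extension $K_a/\mathbb F_q(t)$ split at $\infty$. Let $K_a^{\#}$ be its maximal unramified Galois extension that is split above $\infty$ and of degree prime to $q(q-1)|\Gamma|$. Then $\Gamma$ acts on $\mathrm{Gal}(K_a^\#/K_a)$.

A $\Gamma$-group $H$ is *admissible* if its order is prime to $|\Gamma|$ and it is generated by the elements $h^{-1}\gamma(h)$. Only admissible groups occur as quotients of $\mathrm{Gal}(K_a^\#/K_a)$ [LWZB, §2].

**Theorem 1.1.** *Let $H$ be a finite admissible $\Gamma$-group, and suppose that*
$$H^1(Y^{\mathrm{sm}}(\mathbb C),\mathbb Z/|H|\mathbb Z)=0.\tag{1}$$
*There are $p_0$ and $c>0$ such that for every $q$ with $p>p_0$ and $(q-1,|H|)=1$, as $d\to\infty$,*
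$$\frac1{|\mathcal E_d|}\sum_{a\in\mathcal E_d}|\mathrm{Sur}_\Gamma(\mathrm{Gal}(K_a^\#/K_a),H)|=[H:H^\Gamma]^{-1}+O_q(q^{-cd}).$$

Some hypothesis like (1) is needed, since an unramified cover of $Y$ specializes to an unramified extension of every $K_a$. Condition (1) holds for all $H$ when $Y$ is smooth and simply connected. Examples are $(\mathbb P^1)^n$, and cyclic covers of $\mathbb P^m$, $m\ge2$, branched along a smooth hypersurface. Class field theory gives the following special case.

**Corollary 1.2.** *Let $n\ge2$, and let $H$ be a finite $S_n$-module of order prime to $n!$ with $H^{S_n}=0$. Fix $q$ of sufficiently large characteristic with $(q-1,|H|)=1$. Let $f\in\mathbb F_q[t][x]$ range over the polynomials of degree $n$ in $x$ and $d$ in $t$ whose discriminant is squarefree of degree $(2n-2)d$ and whose splitting field $K_f$ is split at $\infty$. As $d\to\infty$, the average of $|\mathrm{Sur}_{S_n}(\mathrm{Cl}(\mathcal O_{K_f}),H)|$ tends to $|H|^{-1}$.*

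The numbers $[H:H^\Gamma]^{-1}$ are the moments of the probability measure $\mu_\Gamma$ of [LWZB], and they determine it. For a finite set $\mathcal C$ of finite $\Gamma$-groups, write $X^{\mathcal C}$ for the pro-$\mathcal C$ completion of $X$.

**Corollary 1.3.** *Let $M$ be the product of the orders of the groups in $\mathcal C$. Suppose that $(M,2|\Gamma|)=1$ and $H^1(Y^{\mathrm{sm}}(\mathbb C),\mathbb Z/M\mathbb Z)=0$. Then for every finite $\Gamma$-group $H$,*
$$\lim_{\substack{p\to\infty\\(q-1,M)=1}}\ \limsup_{d\to\infty}\ \Big|\operatorname*{Prob}_{a\in\mathcal E_d}\big(\mathrm{Gal}(K_a^\#/K_a)^{\mathcal C}\simeq H\big)-\mu_\Gamma(X^{\mathcal C}\simeq H)\Big|=0.$$

### 1.3. Previous work

For the family of all $\Gamma$-extensions, Liu, Wood and Zureick-Brown [LWZB] found the moments with $q\to\infty$ first. Ellenberg, Venkatesh and Westerland [EVW] introduced homological stability in order to let the discriminant grow first. Landesman and Levy [LL1, LL2] computed the stable homology of Hurwitz spaces and obtained the moments for fixed large $q$. Later work treats roots of unity [SW], prime conductors [ES] and error terms [Ma]; see the survey [E]. In all of these results the branch locus ranges over a full configuration space.

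For other families of curves, big monodromy gives class group statistics with $q\to\infty$ first, as in Achter's work [A]. Over $\mathbb Q$, there are results on the average $2$-torsion in class groups of fields defined by binary forms [HSV]. Specialization has also long been used to construct large class groups [GL]. We know of no earlier determination, for fixed $q$, of even the abelian moments in Theorem 1.1 for a general cover.

### 1.4. Methods and outline of the paper

In Section 2 we reduce Theorem 1.1 to a cohomological statement. It says that the space of maps $a\colon\mathbb P^1\to\mathbb P^m$, and its finite cover parametrizing unramified $H$-extensions of $K_a$, have the same cohomology in a range linear in $d$.

Although branch points cannot move freely, *base points* can. Near a map with a base point, a small disc of $\mathbb P^1$ carries a bubble. The monodromy around this disc lies in $H$, and we call it the *flux*. Bubbles with non-trivial flux behave like the branch points of a Hurwitz space. Bubbles with trivial flux detect whether a cover is connected, by an argument akin to one in [LL1]. Section 3 proves a vanishing theorem for each kind.

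It remains to show that all low-degree cohomology is seen by many such bubbles. Section 4 proves this locally, in degree $0$, at one base point of high multiplicity. Sections 5–7 pass to a linear range by imposing such base points at $\varepsilon d$ places and applying the Künneth formula. The underlying Lefschetz argument with perverse sheaves goes back to Deligne and Goresky–MacPherson; see [S1] for a use of it in function field counting.

### 1.5. Other remarks

The bound $p_0$ depends on $H$, so a given $q$ receives only finitely many moments. The same is true of the known results for all $\Gamma$-extensions. We treat only squarefree $\Delta(a)$, which holds for a proportion $1-O(1/q)$ of all $a$.

### 1.6. Basic definitions and notation

Throughout, $H\neq1$ is admissible and satisfies (1). Its order is odd, since it is prime to $q-1$, so $H$ is solvable. We put $G=H\rtimes\Gamma$ and $s=|H|$. Constants depend only on the cover and on $H$, and $p$ and $d$ are large. In characteristic $p$, cohomology is taken over $\overline{\mathbb F}_p$ with $\mathbb Q_\lambda$-coefficients, $\lambda\ne p$.

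All our Galois groups have order prime to $p$. Their Hurwitz spaces lift to finite étale covers of configuration spaces over the Witt vectors, and ordered configuration spaces have relative normal crossings compactifications. Hence the cohomology and the monodromy groups, both global and near collisions of branch points, are the same as over $\mathbb C$ (see [EVW, §7]).

We therefore describe covers by tuples of monodromy elements. Near a collision, the local fundamental group acts through the braid groups of the colliding clusters. Constructions that commute with these braid groups, such as restricting a cover to the disc around a cluster or regluing it along that disc, make sense étale locally near the collision.

## 2. From cohomology to moments

In this section we deduce Theorem 1.1 from Theorem 2.2, whose proof occupies the rest of the paper. Call $H$ *saturated* if $H_2(G,\mathbb Z)$ has order prime to $|H|$.

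**Lemma 2.1.** *It suffices to prove Theorem 1.1 for saturated $H$.*

*Proof.* By admissibility $G^{\mathrm{ab}}=\Gamma^{\mathrm{ab}}$. So $G$ has a universal central extension $\widetilde G=\widetilde H\rtimes\Gamma$ with respect to the primes dividing $|H|$, and $H_1(\widetilde G)$ and $H_2(\widetilde G)$ have order prime to $|H|$. Thus $\widetilde H$ is admissible and saturated. Its order has the same prime factors as $|H|$, and $[\widetilde H:\widetilde H^\Gamma]=[H:H^\Gamma]$.

The group $\mathrm{Gal}(K_a^\#/K_a)$ has Property E [LWZB, §2]: its equivariant surjections lift along non-split central extensions by $\mathbb Z/\ell\mathbb Z$ with trivial $\Gamma$-action, for primes $\ell\nmid q(q-1)|\Gamma|$. So each surjection to $H$ lifts to $\widetilde H$. Two lifts differ by a $\Gamma$-invariant homomorphism, which is trivial by admissibility. ∎

From now on $H$ is saturated. Let $X=X_d$ be the affine space of $(m+1)$-tuples of polynomials of degree at most $d$. Let $U=U_d\subset X$ be the open set where $\Delta(a)$ is squarefree of degree $kd$. For $a\in U$, the pullback $C_a$ of $Y$ is a smooth curve, and it is connected by the proof of Lemma 5.2.

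Let $\mathcal H_\Gamma\to U$ parametrize a point of $C_a$ over $\infty$. Let $\mathcal H_G\to\mathcal H_\Gamma$ parametrize connected $G$-covers of $\mathbb P^1$ that lift $C_a$ and are étale over it, together with a lift of that point. Both maps are finite étale, the second being pulled back from the Hurwitz schemes of [LWZB, §11].

**Theorem 2.2.** *There is $c>0$ such that $H^i(\mathcal H_\Gamma)\to H^i(\mathcal H_G)$ is an isomorphism for $i\le cd$.*

We also need to bound the number of Frobenius eigenvalues. Put $\kappa(x)=\prod_{i\le|G|}(x^i-1)^{|G|}$.

**Lemma 2.3.** *As a function of $j\geq 1$, the number $\kappa(q^j)\,\#\mathcal H_G(\mathbb F_{q^j})$ is a sum of at most $A^d$ terms $\pm\alpha^j$, where $A$ is a constant. The same holds for $\mathcal H_\Gamma$.*

*Proof.* The structure sheaf of a connected $G$-cover pushes forward to $\mathcal A=\mathcal O\oplus\bigoplus\mathcal O(-n_i)$ with $0<n_i=O(d)$. There are polynomially many such bundles. Fix one, and consider the variety of the following data:

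- a tuple $a$, an inverse of the coefficient of $t^{kd}$ in $\Delta(a)$, and polynomials $u,w$ of degree less than $kd$ with $u\Delta(a)+w\Delta(a)'=1$;
- a commutative algebra structure on $\mathcal A$ with a $G$-action, and an equivariant isomorphism of its fibre at $\infty$ with the algebra of functions on $G$;
- an equivariant map $\operatorname{Spec}\mathcal A\to Y$ over $a$, given by the images of fixed generators of the homogeneous coordinate ring of $Y$;
- a non-zero scalar $\beta$ with $\operatorname{disc}\mathcal A=\beta\,(\operatorname{disc}C_a)^{|H|}$.

The polynomials $u,w$ are unique, and the last condition says that $\operatorname{Spec}\mathcal A\to C_a$ is étale. So the number of points of this variety is $|\operatorname{Aut}\mathcal A|$ times the number of points of $\mathcal H_G$ with bundle $\mathcal A$. Up to a power of $q^j$, the polynomial $|\operatorname{Aut}\mathcal A|$ divides $\kappa(q^j)$.

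The variety is defined by $O(d)$ equations of bounded degree in $O(d)$ variables. By Katz's bound [K], the sum of its compactly supported Betti numbers is $e^{O(d)}$. The trace formula gives the lemma. ∎

*Proof of Theorem 1.1.* By the correspondence in [LWZB, §9],
$$\#\mathcal H_\Gamma(\mathbb F_q)=|\Gamma||\mathcal E_d|,\qquad \#\mathcal H_G(\mathbb F_q)=|\Gamma|[H:H^\Gamma]\sum_{a\in\mathcal E_d}|\mathrm{Sur}_\Gamma(\mathrm{Gal}(K_a^\#/K_a),H)|.$$
By Theorem 2.2, Poincaré duality and Deligne's bounds, $\#\mathcal H_G(\mathbb F_{q^j})-\#\mathcal H_\Gamma(\mathbb F_{q^j})$ is a sum of terms $\pm\alpha^j$ with $|\alpha|\le q^{\dim X-cd/2}$. Multiply by $\kappa(q^j)$. Distinct functions $j\mapsto\alpha^j$ are linearly independent, so by Lemma 2.3 at most $2A^d$ terms survive cancellation. The difference at $j=1$ is therefore $O(A^dq^{\dim X-cd/2})$.

By Lang–Weil, $a(\infty)$ is a split point outside $\Delta$ for a proportion at least $1/(2|\Gamma|)$ of all $a$. By Poonen's squarefree sieve [P], the density of squarefree values of $\Delta$ is the product of the local densities, which is $1-O(1/q)$. Hence $|\mathcal E_d|\gg q^{\dim X}$ for large $d$. Taking $p_0^{c/4}>A$ proves the theorem, with $c/4$ in place of $c$. ∎

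*Proof of Corollary 1.3.* If it fails, we can choose a sequence of counterexamples $(q_i,d_i)$ with $p_i\to\infty$ and $d_i$ so large that every moment of level $\mathcal C$ converges to that of $\mu_\Gamma$. Sawin [S2] proved that convergence of moments implies convergence of measures on $\Gamma$-groups of level $\mathcal C$, when the moments of the limit grow at most polynomially. This is a contradiction. ∎

## 3. Marked covers of a disc with holes

In this section we work over $\mathbb C$. Let $\Sigma$ be a closed disc with finitely many interior points, called *holes*, removed. Covers are pointed over a base point on the boundary.

Let $\Lambda$ be a finite group, let $c_1,\dots,c_\nu$ be distinct conjugacy classes, and let $N$ be the subgroup they generate. Consider the space of connected $\Lambda$-covers of $\Sigma$ with $n_i$ unordered branch points of class $c_i$ and arbitrary monodromy at the holes. On a component $Z$, the covering $\Sigma_i\to\Sigma$ with fibre $c_i/N$ is constant, and the branch points of class $c_i$ lift to it. So $Z$ maps to the space $Z'$ of configurations of $n_i$ points in $\Sigma_i$, for all $i$, with distinct images in $\Sigma$.

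**Theorem 3.1** (Landesman–Levy). *There is a constant $A$, depending only on $\Lambda$, such that $H_j(Z,\mathbb Q)\to H_j(Z',\mathbb Q)$ is an isomorphism if all $n_i>A(j+1)$.*

This is the computation of the stable homology of Hurwitz modules in [LL2, §1.4], for the module of $\Lambda$-covers of $\Sigma$, applied to each class in turn. It matters to us that $A$ is independent of the number of holes.

Now let $\Phi\to\Gamma$ be a surjection of finite groups with kernel $\Phi_0$, and put $\widehat G=H\rtimes\Phi=G\times_\Gamma\Phi$. Fix a connected $\Phi$-cover $\overline\Sigma\to\Sigma$ with monodromy $\phi_j$ at the $j$th hole. Let $\phi_j^\circ$ generate $\langle\phi_j\rangle\cap\Phi_0$. We assume:

$(*)$ *Every homomorphism $\Phi_0\to\mathbb Z/s\mathbb Z$ that kills all $\Phi$-conjugates of the $\phi_j^\circ$ is trivial.*

Some holes with $\phi_j=1$ are declared *special*, and the others *ordinary*. A *lift* is a $\widehat G$-cover lifting $\overline\Sigma$, possibly with further branch points, whose monodromy is $H$-conjugate to $\phi_j$ at each ordinary hole and lies in $\Phi$ along the boundary.

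**Lemma 3.2.** *A lift is connected if its associated $G$-cover is connected.*

*Proof.* Let $N$ be the intersection of its monodromy group with $H$. By Goursat's lemma, $\Phi$ surjects onto $G/N$ over $\Gamma$. The resulting surjection $\Phi_0\to H/N$ kills the conjugates of the $\phi_j^\circ$. As $H$ is solvable, $(*)$ gives $N=H$. ∎

Let $g_1,\dots,g_\nu\in H$ be non-trivial and pairwise non-conjugate in $G$, with normal closure $H$. Let $\mathcal Z$ be the space of connected lifts with $n_i$ unordered branch points of class $g_i$, each carrying a *mark*: a point of the cover above it with inertia generator $g_i$. Each special hole also carries a mark, with prescribed inertia generator in $H$ and prescribed image in the $\Phi$-cover. Let $\mathcal B$ be the space of configurations of $n_1,\dots,n_\nu$ points of $\overline\Sigma$ with distinct images in $\Sigma$.

**Proposition 3.3.** *There is a constant $A$, depending only on $\widehat G$, such that $H_j(\mathcal Z,\mathbb Q)\to H_j(\mathcal B,\mathbb Q)$ is an isomorphism if all $n_i>A(j+1)$.*

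*Proof.* We first show that $\mathcal Z$ is connected and non-empty, following the Conway–Parker argument [FV, W].

A marked branch point has a *label* $x=y\langle g_i\rangle$ in $L=\bigsqcup_i\widehat G/\langle g_i\rangle$, with monodromy $\mu(x)=yg_iy^{-1}$. A point of $\mathcal Z$ over a fixed configuration is a word in $L$ together with one entry for each hole. Each entry ranges over a single $H$-orbit.

Call $s$ adjacent copies of one label a *block*. A block has trivial total monodromy, so it can be carried around any loop without changing anything else. If one more copy of its label remains, the rest of the cover is connected, and the block can be replaced by any $\widehat G$-translate. Let $\Omega_i$ consist of one block for each label in $\widehat G/\langle g_i\rangle$. By the pigeonhole principle, we can bring the word to the form $v\prod\Omega_i^{m_i}$, with $v$ of bounded length, without changing the entries at the holes.

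In this form every label is available. Carrying a point around one hole translates the entry there by an element $\mu(x)^{\pm1}$ of our choice and fixes the other entries. These elements generate $H$. Restoring the form after each move, we can make all entries standard, with $\phi_j$ at the ordinary holes.

Let $E_0$ be the group generated by $L$ with relations $xx'x^{-1}=\mu(x)\cdot x'$. It is the monoid of braid orbits of words, localized at the central element $\Omega=\prod\Omega_i$. The map $\mu\colon E_0\to H$ has central kernel $Z_0$. Carrying the last part $w$ of a word around an ordinary hole involves a fixed conjugate $\psi_j$ of $\phi_j^{\pm1}$. If $\mu(w)$ commutes with $\psi_j$, this replaces $w$ by $\psi_j(w)$ and preserves the entries. Let $E$ be the quotient of $E_0$ by all the resulting central elements $w^{-1}\psi_j(w)$.

We claim that $\mu$ and the degrees give an isomorphism $E\to H\times\mathbb Z^\nu$. Let $Z_1=\ker(E\to H)$. Taking $w\in Z_0$ shows that $\widehat G$ acts on $E$, and acts trivially on $Z_1$. Thus $\Phi_0$ acts through a homomorphism $\Phi_0\to\mathrm{Hom}(H,Z_1)$.

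The image of $\phi_j^\circ$ is $\phi_j$-invariant, so it kills $[H,\phi_j]$. It kills $C_H(\phi_j)$ by the definition of $E$. These two subgroups generate $H$, as $\phi_j$ acts with order prime to $|H|$. By $(*)$, the group $\Phi_0$ acts trivially on $E$.

Hence $E\rtimes\Gamma$ is a central extension of $G$ that splits over $\Gamma$. Since $H$ is admissible and saturated, $H_i(\Gamma)\to H_i(G)$ is an isomorphism for $i\le2$. So the extension splits, and $E=H\times Z_1$ as $\Gamma$-groups. Taking coinvariants of the abelianization gives $Z_1=\mathbb Z^\nu$, which proves the claim.

Now consider two points with standard entries and words $v\prod\Omega_i^{m_i}$ and $v'\prod\Omega_i^{m_i}$. By the claim, $v=v'$ in $E$. So $v\Omega^M$ and $v'\Omega^M$ are related by our moves for some $M$. There are finitely many possibilities for $v$, $v'$ and the set $\{\psi_j\}$, so $M$ is bounded independently of $\Sigma$. Thus $\mathcal Z$ is connected for large $n_i$. It is non-empty by the surjectivity in the claim.

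To apply Theorem 3.1, we encode the marks in a larger group. Let $V=\mathbb F_2[\widehat G]$. Lift the monodromy of a point of $\mathcal Z$ to $V\rtimes\widehat G$, sending a loop with label $y\langle g\rangle$ to the $y$-conjugate of $([1],g)$. Do this also at the special holes, and lift the other loops arbitrarily. Let $\Lambda$ be the image.

The label of such an element $(u,g')$ is recovered from the class of $u$ in the $g'$-coinvariants of $V$. Since $g'$ has odd order, two elements of $\Lambda$ with the same label are conjugate by an element of $(1-g')(\Lambda\cap V)$. For moving points, this subgroup lies in the normal closure $N$ of their monodromy. So the points of the $i$th kind lie in one class $c_i$ of $\Lambda$, and $c_i/N=\Phi$.

We obtain connected finite covers $Z\to\mathcal Z\to\mathcal B$ whose composite is the map of Theorem 3.1. Finite covers are surjective on rational homology, so the proposition follows. ∎

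**Lemma 3.4.** *Let $\mathcal N$ be a local system on $\Sigma$ with $H^0(\Sigma,\mathcal N)=0$. On the space of $n$ distinct ordered points of $\Sigma$, the local system $\mathcal N^{\boxtimes n}$ has no cohomology in degrees below $n/2$.*

*Proof.* Use the Leray spectral sequence for the inclusion in $\Sigma^n$ [T]. Its terms are sums, over partitions of the points into parts $P$, of copies of $\bigotimes_PH^*(\Sigma,\mathcal N^{\otimes|P|})$ shifted up by $\sum(|P|-1)$. Each part contributes degree at least $|P|/2$. ∎

## 4. Bubbles

In this section we prove the local input. We work over $\mathbb C$. The statements concern finitely many covers of fixed varieties, so by spreading out they also hold for large $p$.

Fix a vector $y$ with $\Delta(y)\ne0$. Choose a squarefree multiple $F$ of $\Delta$ that vanishes at $y$ and on every line through $y$ not transversal to $\Delta$. Put $\mathbb P^\circ=\{F\neq0\}$. By Zariski's theorem, $Y$ is connected over the line $\overline{xy}$ for $x\in\mathbb P^\circ$.

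A *bubble* of degree $r$ at $x$ is a polynomial vector $b(\tau)=x\tau^r+\cdots$ with $\Delta(b)$ squarefree of degree $kr$. After choosing a point of $Y$ over $x$, it gives a tuple $(\gamma_j)$ in $\Gamma$ with product $1$. A *state* is a tuple $(t_j)$ in $G$ with each $t_j$ conjugate to $\gamma_j$ under $H$. Its *image* is the subgroup generated by the $t_j$, and its *flux* is their product, which lies in $H$. The fundamental group $\Pi$ of the space of bubbles of degree $r$ at $x$ acts on states.

Take $r=(2s+2)|H|^k$. Consider a bubble $\tau^sb'+\eta y$, where $b'$ is a bubble with $b'(0)\in\mathbb P^\circ$ and $\eta$ is small. It has $ks$ branch points in a small disc $\delta$. We call $\delta$ *redundant* for a state if removing $\delta$ does not change the image. If the flux of $\delta$ is trivial, we can *twist* the state by conjugating the entries in $\delta$ by any $h\in H$.

**Lemma 4.1.** *Let $x\in\mathbb P^\circ$, and let $N\subsetneq H$ be normal in $G$. Let $\mathcal S$ be a $\Pi$-stable set of states. Suppose that whenever $\delta$ is redundant for $\sigma\in\mathcal S$:*

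1. *the flux of $\delta$ lies in $N$;*
2. *if this flux is trivial, all twists of $\sigma$ lie in $\mathcal S$.*

*Then $\mathcal S$ is empty.*

*Proof.* The space of bubbles of degree $r-s$ with a bubble of degree $s$ attached is irreducible. So the discs arising from all such degenerations form one $\Pi$-orbit, and both conditions hold for each of them.

Suppose that $\sigma\in\mathcal S$. Move to the bubble $x+y\sum_{j=1}^r\eta/(\tau-j)$, with denominators cleared. Its branch points form $r$ identical clusters, each a copy of the line $\overline{xy}$. Braiding the poles moves a cluster past its neighbour, keeping its own tuple and conjugating the neighbour's. By the choice of $r$, we may assume that $\sigma$ begins with $2s+2$ copies of one tuple $\mathbf t=(t_1,\dots,t_k)$.

Any $s$ adjacent copies fill a redundant disc of trivial flux. Applying (2) twice, for any $h\in H$ we may replace the first $2s$ copies by $\mathbf t^h$ and stay in $\mathcal S$.

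Use a coordinate on the line with $x=0$ and $y=\infty$. For small $\eta$, the degree two bubble $\tau\mapsto\eta/(\tau^2-1)$ has one cluster on each side of the imaginary axis. Move its critical value $-\eta$ around the $i$th branch point of the line. This gives a half twist along an arc that joins the $i$th points of the two clusters and crosses the axis once. Let $w$ and $w'$ be the monodromies about the ends of the arc. In the appropriate direction, the half twist changes the flux of the first cluster from $\alpha w$ to $\alpha w'$.

Apply this to clusters $2s$ and $2s+1$. Then $w=w_0^h$, where $w_0$ is conjugate to $t_i$, and neither $w_0$ nor $w'$ depends on $h$. The disc around clusters $s+1,\dots,2s$ now has flux $(w_0^h)^{-1}w'$. It is redundant, because copies of both $\mathbf t^h$ and $\mathbf t$ remain outside it.

By (1), $w_0^h\equiv w'\pmod N$ for all $h$. So every $t_i$ centralizes $H/N$. The $t_i$ generate a subgroup that surjects onto $\Gamma$, and hence contains a conjugate of $\Gamma$. This contradicts admissibility. ∎

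We now choose the group $\Phi$. For $x\in\mathbb P^\circ$, consider a point of $Y$ over $x$ together with a state of $x\tau^s+y$, taken modulo the rotation induced by scaling $x$. These form a finite étale cover of $\mathbb P^\circ$ with an action of $G$. Let $\Phi$ be its monodromy group, which surjects onto $\Gamma$.

The fibre over a point of $Y$ is a finite $\widehat G$-set $C$, and flux is an equivariant map $C\to H$. Each element of $C$ is fixed by its flux, since a full rotation acts as conjugation by the flux. By (1) and purity of the branch locus, $(*)$ holds whenever the $\phi_j$ include inertia generators for all components of $F=0$.

## 5. Facts about maps to $\mathbb P^m$

From now on we work over $\overline{\mathbb F}_p$. In this section we show that, outside a set of large codimension, the degenerations of a map at different points are independent.

Regard $a\in X_n$ as a tuple of binary forms. Call it *exceptional* if $F(a)=0$, or if the multiple zeros of $F(a)$ have total multiplicity at least $n/4$.

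**Lemma 5.1.** *For large $n$, the exceptional tuples have codimension at least $n/(8\deg F)$.*

*Proof.* Put $f=\deg F$. For exceptional $a$, the form $F(a)$ vanishes on a divisor $\sum\mu_zz$ with all $\mu_z\ge2$ and degree between $n/4$ and $n$. For a fixed divisor, the conditions at its points are independent.

The condition at $z$ has codimension at least $2$, as $F$ is squarefree. It also has codimension at least $\mu_z/f$. Indeed, make $F$ monic in one variable. Once the other coordinates are fixed, that coordinate has finitely many possible jets of length $\lceil\mu_z/f\rceil$. Letting $z$ vary leaves codimension at least $\max(1,\mu_z/f-1)\ge\mu_z/(2f)$. ∎

**Lemma 5.2.** *If $n$ is large and $a\in X_n$ is not exceptional, the pullback of the $\Phi$-cover by $a$ is connected and satisfies $(*)$.*

*Proof.* Each component of $F=0$ accounts for a simple zero of $F(a)$ in $\mathbb A^1$. This gives $(*)$.

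Let $P$ be the part of $F(a)$ supported at its multiple zeros, and let $A$ be the affine space of tuples congruent to $a$ modulo $P$. Consider the open subset of those $\tilde a$ for which $F(\tilde a)/P$ is squarefree and prime to $P$. It contains $a$, and the monodromy group is constant on it by tameness.

Evaluation at two variable points maps $A\times\mathbb A^2$ dominantly to $(\mathbb A^{m+1})^2$, with geometrically irreducible generic fibre. So the fibre square over $A$ of the pulled-back cover is irreducible. Hence the geometric generic fibre of that cover is connected. ∎

Let $B$ be the space of $e$ distinct ordered points $v_i\in\mathbb A^1$. Take $\xi=(a,(v_i))\in X\times B$ with $\Delta(a)\neq0$. Let $P_i$ be the part of the divisor of $\Delta(a)$ at $v_i$. Let $P_0$ be its part at $\infty$ and at the remaining multiple zeros.

Let $S_i$ parametrize a point $v$, a divisor $P$ of degree $\deg P_i$, and a section of $\mathcal O(d)^{m+1}$ over $P+rv$ on which $\Delta$ vanishes along $P$. Define $S_0$ in the same way, without $v$.

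**Lemma 5.3.** *If $re+\sum_{i\ge0}\deg P_i\le d$, then an étale neighbourhood of $\xi$ is smooth over $S_0\times\prod S_i$. On it, $U$ is the preimage of a product of open subsets.*

*Proof.* By Hensel's lemma, choosing the factors $P_i$ of $\Delta(a)$ is étale at $\xi$. Given these factors and the $v_i$, restriction of $a$ to a divisor of degree at most $d$ is a surjective linear map. Membership in $U$ says that each $P_i$ is reduced and avoids $\infty$. ∎

Say that a complex $K$ on a smooth variety $Z$ *has full depth* if $K[\dim Z]\in{}^pD^{\ge0}$. We use the following standard facts; for the first two see [BBD, §4].

- **(a)** Local systems have full depth. The property is preserved by fibres of maps, by $Rj_*$ for dense open immersions, and by restriction to smooth divisors.
- **(b)** If $K$ has full depth and $W$ is closed of codimension $b$, then $H^j_W(Z,K)=0$ for $j<b$.
- **(c)** A $\mathbb G_m$-equivariant complex on a vector bundle has the same cohomology as its restriction to the zero section, and hence as its restriction to any subbundle.

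## 6. Construction of the complexes $K_I$

Let $N_1,\dots,N_\nu$ be the proper subgroups of $H$ that are normal in $G$. Put $n=\lfloor\varepsilon d\rfloor$ and $e=\nu n$, with $\varepsilon>0$ so small that $(k+2)re\le d/4$. Arrange the $e$ indices in $\nu$ rows of length $n$, one for each of these subgroups. Write $N(i)$ for the subgroup attached to the row of $i$.

For a set $I$ of indices, let $X_I\subset X\times B$ be the locus where
$$a\equiv\eta_iy+x_i(t-v_i)^s\pmod{(t-v_i)^{s+1}},\qquad F(x_i)\neq0,$$
for all $i\in I$, with scalars $\eta_i$ and vectors $x_i$. Let $O_I\subset X_I$ be the locus where all $\eta_i$ vanish. On it $a=a'\prod_{i\in I}(t-v_i)^s$. Let $T_I$ be the preimage of $U$ in the henselization of $X_I$ along $O_I$. For $I\subset J$ there are compatible maps $T_J\to T_I$.

Over $T_I$, each $v_i$ with $i\in I$ is surrounded by a disc $\delta_i$ carrying the bubble $x_i\tau^s+y$. We define two local systems on $T_I$.

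- For $\mathcal F_I$, take the functions on those covers in $\mathcal H_G$ that are connected outside the discs and have, at each $\delta_i$, flux either trivial or outside $N(i)$. For each $i$, divide out the functions that are supported on trivial flux at $\delta_i$ and invariant under twisting at $\delta_i$.
- For $\mathcal T_I$, take the functions of a point of $\mathcal H_\Gamma$ and, for each $i\in I$, an $H$-conjugacy class of states in $\delta_i$ with flux outside $N(i)$.

Pullback and extension by zero give a map $\mathcal T_I\to\mathcal F_I$. For $I\subset J$, restriction gives $\mathcal F_I\to\mathcal F_J$ and pullback gives $\mathcal T_I\to\mathcal T_J$ on $T_J$. These maps commute, since twisting at a new disc changes neither the data in the old discs nor the connectedness outside all the discs.

For $\mathcal M=\mathcal F$ or $\mathcal T$, let $\Psi_I(\mathcal M)$ be the restriction to $O_I$ of $Rj_*\mathcal M_I$, where $j$ is the inclusion of $T_I$ in the henselization. Let $K_I(\mathcal M)$ be its derived pushforward to $X\times B$. These complexes are $\mathbb G_m$-equivariant.

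They come from a diagram of schemes and sheaves, so they form a commutative cube indexed by $I$. The group $\mathfrak S$ of row-preserving permutations acts on the whole diagram. Put
$$Q_I=\operatorname{Cone}\big(R\Gamma(X\times B,K_I(\mathcal T))\to R\Gamma(X\times B,K_I(\mathcal F))\big).$$
Then $Q_\emptyset=Q\otimes R\Gamma(B)$, where $Q$ is the cone of $R\Gamma(\mathcal H_\Gamma)\to R\Gamma(\mathcal H_G)$.

## 7. Proof of Theorem 2.2

We show that $Q_\emptyset$ is determined by the $Q_I$ with $I$ large, and that these have no symmetric cohomology in low degrees. The constant $c>0$ may decrease from one statement to the next.

**Proposition 7.1.** *If $I$ omits more than $n/2$ indices, the total fibre of the cube $(Q_J)_{J\supset I}$ has no cohomology in degrees at most $cd$.*

*Proof.* It suffices to treat the total fibre $\Theta$ of $(K_J(\mathcal M))_{J\supset I}$, for $\mathcal M=\mathcal F$ and for $\mathcal M=\mathcal T$.

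Let $D\subset X\times B$ be the subbundle where $a=a'\prod_{i=1}^e(t-v_i)^r$. By (c), we may compute cohomology on $D$. Each $K_J$ has full depth on the closure of $O_J$, which is a bundle containing $D$. By (a), $\Theta|_D$ has full depth. By (b) and Lemma 5.1, we may discard the closure of the locus where $a'$ is exceptional. It remains to show that at any other $\xi\in D$, the stalk $\Theta_\xi$ lies in degrees at least $e-|I|$.

Lemma 5.3 applies at $\xi$. The conditions defining $X_J$ and $O_J$ are pulled back from the separate factors $S_i$. A cover near $\xi$ is a tuple with one segment for each factor, and each local fundamental group acts only on its own segment.

Take $\mathcal M=\mathcal F$. Let $G_i$ be the subgroup generated by the $i$th segment, with $\delta_i$ removed if $i\in J$. Decompose $\mathcal F_J$ according to the $G_i$ and the total monodromies of the clusters. These data determine whether the product relation and the connectedness condition hold. So each summand is an external tensor product.

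The maps of the cube can only decrease the $G_i$, so we may filter the cube by $\sum|G_i|$. By smooth base change and the Künneth formula, each graded piece of the cube of stalks is a sum of tensor products. Each product consists of a complex in non-negative degrees and one arrow $A_i\to A_i'$ for each $i\notin I$. Here $A_i$ and $A_i'$ also lie in non-negative degrees. We claim that each arrow is injective on $H^0$.

An element of $H^0(A_i)$ is a function $\varphi$ on the $i$th segments, supported on those with image $G_i$ and invariant under the local fundamental group. The point $\xi$ has a generization with a base point of multiplicity exactly $r$ at $v_i$ and general leading coefficient $x$. Near this point we have the maps
$$\epsilon^rb\big((t-v_i)/\epsilon\big)+O\big((t-v_i)^{r+1}\big)$$
for every bubble $b$ of degree $r$ at $x$. So the local fundamental group contains the image of $\Pi$, acting on the entries in that bubble. The disc $\delta$ of Section 4 occurs as $\delta_i$.

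Suppose that $\varphi$ maps to zero. Fix the entries outside the bubble, and let $\mathcal S$ be the support of $\varphi$. If $\delta$ is redundant for $\sigma\in\mathcal S$, then removing $\delta$ leaves the image $G_i$, so $\sigma$ is seen in the graded piece. By the definition of $\mathcal F_J$, the flux of $\delta$ lies in $N(i)$, and if it is trivial then $\varphi$ is constant on the twists of $\sigma$. Lemma 4.1 gives $\mathcal S=\emptyset$. Thus $\varphi=0$, as claimed.

The fibre of each arrow therefore lies in degrees at least $1$. Their tensor product lies in degrees at least $e-|I|$.

For $\mathcal M=\mathcal T$, the cube of stalks is already such a tensor product. On $H^0$ each arrow is the inclusion of the constant functions. This is injective, because states with flux outside $N(i)$ exist, by Lemma 4.1 applied to the set of all states. ∎

**Proposition 7.2.** *Let $I_0\subset I$ contain at least $n/2$ indices in each row. For $j\le cd$, no non-zero element of $H^j(Q_I)$ is fixed by all row-preserving permutations of $I_0$.*

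*Proof.* By (b) and Lemma 5.1, we may remove from $O_I$ the closure of the locus where $a'$ is exceptional. In what remains, let $Z_I$ be the open set where $a'\in U_{d-s|I|}$. By Lemma 5.3 and the Künneth formula, $\Psi_I$ is the derived pushforward of its restriction to $Z_I$. So we may compute on $Z_I$.

Near $Z_I$, the complement of $U$ is the normal crossings divisor $\prod\eta_i=0$. The monodromy about $\eta_i=0$ is the rotation of the $i$th bubble, which is finite and tame. Write $\overline{\mathcal M}$ for the invariants of $\mathcal M_I$ under these rotations. The $b$th cohomology sheaf of $\Psi_I(\mathcal M)$ is a sum of copies of $\overline{\mathcal M}$, indexed by the subsets $R\subset I$ of size $b$.

We only need $b\le n/4$. It therefore suffices to show that the kernel and cokernel of $\overline{\mathcal T}\to\overline{\mathcal F}$ have no cohomology in degrees at most $cd$ that is fixed by the row-preserving permutations of $I_0\setminus R$.

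Modulo rotations, a cover consists of a connected $G$-cover of $\mathbb P^1\setminus\{v_i\}_{i\in I}$ lifting $C_{a'}$, and a label in $C$ at each $v_i$ whose flux is the local monodromy. Decompose both sheaves according to the $\widehat G$-orbits of the labels, and fix a summand. In each row, some orbit occurs for at least $n/(4|C|)$ indices of $I_0\setminus R$. Choose one such orbit in each row.

We will let some of these points move, unordered within each orbit, and fix $a'$ and all the other points. This defines a smooth map whose fibres are configuration spaces of a punctured line $\Sigma$. By Poincaré duality and proper base change, it is enough to prove the vanishing on each geometric fibre.

The ordinary holes of $\Sigma$ are the zeros of $F(a')$ and the $v_i$ with $i\notin I$. The special holes are the fixed $v_i$ with $i\in I$. By Lemma 5.2, and comparison with $\mathbb C$, we are in the setting of Section 3. There are two cases.

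*Case 1: some chosen orbit has trivial flux.* Move only the points with this orbit. The summand of $\overline{\mathcal T}$ is zero. The $G$-cover of $\Sigma$ does not change as the points move. So, after ordering them, the summand of $\overline{\mathcal F}$ is a sum of local systems $\mathcal N^{\boxtimes n'}$ with $n'\ge n/(4|C|)$.

Here $\mathcal N$ is the space of functions on the orbit modulo the $H$-invariant ones. By Lemma 3.2, $\pi_1(\Sigma)$ acts through all of $\widehat G$, so $H^0(\Sigma,\mathcal N)=0$. Lemma 3.4 gives the vanishing.

*Case 2: every chosen orbit has flux outside the subgroup of its row.* Then no $N_i$ contains all these fluxes, so they normally generate $H$. Move the points of one chosen orbit for each conjugacy class of flux that occurs.

An orbit with flux $g$ is a quotient of $\widehat G/\langle g\rangle$, so labels can be lifted to marks. By Proposition 3.3, every collection of $H$-orbits of labels occurs. Hence $\overline{\mathcal T}\to\overline{\mathcal F}$ is injective on our summand.

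Consider the functions on labelled covers, modulo those that depend only on the point of $\mathcal H_\Gamma$ and the $H$-orbits of the labels. Our cokernel is a quotient of this local system, because such functions map to zero if some label has trivial flux, and otherwise come from $\overline{\mathcal T}$.

This local system embeds in the corresponding quotient for marked covers, which has no cohomology in degrees at most $cd$ by Proposition 3.3. All these local systems have finite monodromy, so subquotients are direct summands. The vanishing follows. ∎

*Proof of Theorem 2.2.* Let $\mathcal P$ be the poset of sets $I$ that omit at most $n/2$ indices. Add the remaining sets to $\mathcal P$ one at a time, in order of decreasing size. Adding $I$ changes the homotopy limit of the $Q_J$ by the total fibre of $(Q_J)_{J\supset I}$. The last homotopy limit is $Q_\emptyset$. By Proposition 7.1, there is an $\mathfrak S$-equivariant injection
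$$H^j(Q_\emptyset)\hookrightarrow H^j\big(\operatorname{holim}_{I\in\mathcal P}Q_I\big)\qquad(j\le cd).$$

The right side is computed by an equivariant spectral sequence with
$$E_1^{u,w}=\bigoplus_{I_0\subsetneq\dots\subsetneq I_u\text{ in }\mathcal P}H^w(Q_{I_u}).$$
The stabilizer of a chain contains the row-preserving permutations of $I_0$, and $I_0$ has at least $n/2$ indices in each row. By Proposition 7.2, $E_1^{u,w}$ has no $\mathfrak S$-invariants for $w\le cd$.

Hence $H^j(Q_\emptyset)^{\mathfrak S}=0$ for $j\le cd$. This space contains $H^j(Q)\otimes H^0(B)$. So $H^j(Q)=0$ for $j\le cd$, which is the theorem. ∎
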